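\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{On reducibility of algebraic curves $A(x)=B(y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Davenport--Lewis--Schinzel problem for rational functions, up to finitely many monodromy groups. For $A,B\in\C(z)$, the curve $A(x)=B(y)$ is reducible if and only if $A$ and $B$ have a common compositional left factor, or left factors forming a reducible pair of absolutely bounded degree, or left factors from one of seven infinite series, which we describe. The result extends to coverings of bounded genus. We give applications to trigonometric polynomials and to the Hilbert irreducibility theorem.
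\end{abstract}
\maketitle

\section{Introduction}
Let $A$ and $B$ be non-constant rational functions with complex coefficients. Non-constant solutions of the functional equation
\begin{equation}\label{fe} A\circ W_1=B\circ W_2\end{equation}
parametrize irreducible components of the curve
\begin{equation}\label{cu} A(x)=B(y).\end{equation}
When this curve is irreducible, its genus can be read off from the ramification of $A$ and $B$. This is the basis of Ritt's solution \cite{ritt} of \eqref{fe} in polynomials. When it is reducible, no such formula is available for the components, and this is a principal obstacle in the study of \eqref{fe} (see \cite{fr2}, \cite{plow}). Reducible curves do contribute solutions. For instance, in Pakovich's description of double decompositions of Laurent and trigonometric polynomials \cite{plau}, \cite{ptrig}, one series comes from the curves $T_{nl}(x)+T_{ml}(y)=0$, where $T_n$ is the Chebyshev polynomial, and these are reducible for $l>2$. It is therefore a basic problem to find all $A,B$ for which \eqref{cu} is reducible.

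For polynomials, this problem goes back to Davenport, Lewis, and Schinzel \cite{dls}. Fried \cite{fr1} reduced it to the case where $A$ and $B$ have the same Galois closure. For indecomposable polynomials the answer was obtained by means of the classification of finite simple groups (see \cite{cc}), and the general polynomial case was settled recently by Behajaina, K\"onig, and Neftin \cite{bkn}. For rational functions much less is known. Neftin and Zieve \cite{nz} found the monodromy groups of \emph{indecomposable} functions of large degree, and K\"onig and Neftin \cite{kn} studied compositions in which all the factors are subject to non-solvability conditions. In this paper we treat arbitrary rational functions, with no assumption on their decompositions.

It costs little to work in a wider setting. By a \emph{covering} we mean a non-constant holomorphic map between compact Riemann surfaces. If $A=\widetilde A\circ W$, we call $\widetilde A$ a \emph{left factor} and $W$ a \emph{right factor} of $A$. Coverings that differ by an isomorphism of their sources are identified. A pair of coverings $A:X\to\Sigma$, $B:Y\to\Sigma$ is \emph{reducible} if the curve \eqref{cu} in $X\times Y$ is reducible. For a covering $F$ of $\Sigma$, denote by $F^{(2)}$ the normalized curve of unordered pairs $\{x,y\}$ with $x\ne y$ and $F(x)=F(y)$. Each of its components is a covering of $\Sigma$. These components correspond to the orbits of the monodromy group of $F$ on the two-element subsets of a generic fiber.

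\begin{theorem}\label{main}
For every $g\ge0$ there is a constant $C(g)$ with the following property. Let $A:X\to\Sigma$ and $B:Y\to\Sigma$ be coverings, where $X$ and $Y$ have genus at most $g$. The pair $A,B$ is reducible if and only if, after interchanging $A$ and $B$ if necessary, they have left factors $\widetilde A$ and $\widetilde B$ of one of the following kinds.

\smallskip
\noindent 1. $\widetilde A=\widetilde B$ and $\deg\widetilde A>1$.

\smallskip
\noindent 2. $\widetilde A$ and $\widetilde B$ are the natural maps
$$E/\mu_m\to E/(E[p]\rtimes\mu_m),\qquad E/\bigl(\Lambda\rtimes(\mu_m\cap\{\pm1\})\bigr)\to E/(E[p]\rtimes\mu_m).$$
Here $E$ is an elliptic curve, $\mu_m$ is a group of its automorphisms of order $m\in\{3,4,6\}$ fixing the origin, $p\ge5$ is a prime, and $\Lambda\subset E[p]$ is a subgroup of order $p$ that is not $\mu_m$-invariant.

\smallskip
\noindent 3. There is a covering $F$ of degree $k\ell$, $\ell\ge7$, with monodromy group $G$ satisfying
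$$\Alt(\ell)^k\le G\le\Sym(\ell)\wr\Sym(k),$$
such that $\widetilde B$ is a component of $F^{(2)}$, $\widetilde A$ is either $F$ or another component of $F^{(2)}$, and $(k,\deg\widetilde A,\deg\widetilde B)$ is one of the triples
$$\bigl(1,\ell,\tfrac{\ell(\ell-1)}2\bigr),\quad(2,2\ell,\ell^2),\quad(2,\ell(\ell-1),\ell^2),\quad(4,2\ell^2,2\ell^2),\quad(4,2\ell^2,4\ell^2).$$

\noindent 4. $\widetilde A,\widetilde B$ is a reducible pair with $\deg\widetilde A,\deg\widetilde B\le C(g)$.
\end{theorem}

For rational functions, $m=3$ does not occur in case 2. The function $\widetilde A$ is then a Latt\`es map of degree $p^2$, and $\deg\widetilde B$ is $2p$ or $3p$. We show in Section 4 that these two series and the five series of case 3 all occur for rational functions, and that none of them can be omitted. Case 4 involves only finitely many monodromy groups. We do not list them, and we do not compute $C(g)$.

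No infinite series survives for polynomials or for real trigonometric polynomials. Under the substitution $z=e^{i\theta}$, the latter become Laurent polynomials with two poles of equal order.

\begin{corollary}\label{trig}
Let each of $A,B$ be a non-constant polynomial or a Laurent polynomial with two poles of equal order. Then \eqref{cu} is reducible if and only if $A$ and $B$ have a common left factor of degree greater than one, or left factors of degree at most $C(0)$ forming a reducible pair.
\end{corollary}

The condition on the poles is essential: the fourth series of case 3 contains pairs of Laurent polynomials of arbitrarily large degree.

Since Theorem \ref{main} covers genus one, it also gives a precise form of the Hilbert irreducibility theorem. Unlike in \cite{kn}, conditions are imposed only on the left factors.

\begin{corollary}\label{hil}
Let $K$ be a number field and $A\in K(z)$, $\deg A>1$. Assume that every indecomposable left factor $U$ of $A$ over $\C$ has degree $n>C(1)$ and monodromy group $\Alt(n)$ or $\Sym(n)$, and that $U^{(2)}$ has genus at least two. Then, for all but finitely many $t\in K$, the numerator of $A(z)-t$ is reducible over $K$ if and only if $t\in V(\PP^1(K))$ for some decomposition $A=V\circ W$ over $K$ with $\deg V>1$.
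\end{corollary}

The proof of Theorem \ref{main} does not analyze $A$ and $B$ one indecomposable factor at a time. We pass to a minimal reducible pair and study a normal subgroup $S$ of its monodromy group that contains its own centralizer. The bound on the genus shows that the orbits of $S$ are small or very special. Here we adapt the method of fixed point ratios of Guralnick and Thompson \cite{gt} to imprimitive groups. Minimality then converts this information on the orbits into a bound for $S$ itself, and hence for the whole group. The classification of finite simple groups enters only through \cite{nz}.

Section 2 deals with monodromy groups that have a transitive normal subgroup of a simple form. Section 3 describes minimal reducible pairs and proves Theorem \ref{main}. Section 4 contains the examples and the proofs of the corollaries.

\section{Normal subgroups of monodromy groups}
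Fix $g$. A quantity is called \emph{bounded} if it has an upper bound depending only on $g$. In this section $f:X\to X'$ is a covering of degree $n$ with $X$ of genus at most $g$. Its monodromy group $\Gamma$ acts on a generic fiber $O$. For $h\in\Gamma$ we denote by $\fix(h)$ the \emph{proportion} of points of $O$ fixed by $h$.

We call $f$ \emph{elementary} if its Galois closure has genus at most one. Then $\Gamma$ is a finite group of automorphisms of a sphere or a torus, and therefore
\begin{equation}\label{el}
\Gamma\text{ has an abelian normal subgroup of index at most $60$ with two generators.}
\end{equation}
On a torus, this subgroup may be taken to be the group of translations contained in $\Gamma$. An elementary $\Gamma$ is solvable unless $\Gamma\cong\Alt(5)$.

We will use the following part of \cite[Theorem 1.1 and the remarks after it]{nz}.

\begin{theorem}[Neftin, Zieve]\label{NZ}
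There is $n_0=n_0(g)$ such that if $f$ is indecomposable, $n\ge n_0$, and $\Gamma$ is not solvable, then either the socle of $\Gamma$ is $\Alt(\ell)$, acting on $\ell$ points or on their two-element subsets, or the socle is $\Alt(\ell)^2$, in the product action on $\ell^2$ points.
\end{theorem}

\begin{lemma}\label{gap}
For $0<\delta<1$ there are $\eps>0$ and $c$, depending only on $g$ and $\delta$, with the following property. If $\fix(h)\le1-\delta$ for all $h\in\Gamma\setminus\{1\}$, then either $f$ is elementary, or $\Gamma$ has a subgroup of index at most $c$ generated by at most $c$ elements $h$ with $\fix(h)\ge\eps$.
\end{lemma}

\begin{proof}
We may assume that $n>168g/\delta$, since otherwise the trivial subgroup will do. Then $X'$ has genus at most one. For $\sigma\in\Gamma$, let $\kappa(\sigma)$ be the number of cycles of $\sigma$ divided by $n$. This is the mean over $O$ of the reciprocal of the cycle length. If $\sigma\ne1$, then $1-\kappa(\sigma)\ge\delta/2$. So if $X'$ is a torus, the Riemann--Hurwitz formula shows that $f$ is unramified, hence elementary.

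Let $X'$ be a sphere, and let $\sigma_1,\dots,\sigma_r\neq 1$ be branch cycles generating $\Gamma$, with $\sigma_1\cdots\sigma_r=1$. Then
\begin{equation}\label{rh}\sum_i(1-\kappa(\sigma_i))\le2+2g/n<2+\delta/84,\end{equation}
and in particular $r\le6/\delta$. Choose an integer $t$, and then $\eps$, so that $(6/\delta)(1/t+t\eps)<\delta/84$. Let $e_i$ be the least $e\le t$ with $\fix(\sigma_i^e)\ge\eps$, and put $e_i=\infty$ if there is no such $e$.

Suppose first that $\sum(1-1/e_i)<2$. Let $\Phi=\langle s_1,\dots,s_r\mid s_1\cdots s_r=1\rangle$, and let $\Phi_0$ be the normal closure of the elements $s_i^{e_i}$ with $e_i<\infty$. The quotient $\Phi/\Phi_0$ is a cyclic group of finite order or a spherical triangle group. Thus $\Phi_0$ has finite index, so it is finitely generated, and hence it is generated by finitely many conjugates of the $s_i^{e_i}$. There are only finitely many possibilities for $(r,e_1,\dots,e_r)$. Therefore the image of $\Phi_0$ in $\Gamma$ is the required subgroup.

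Suppose now that $\sum(1-1/e_i)\ge2$. Put $\delta_i=\delta/(e_i(e_i+1))$ if $e_i<\infty$ and $\sigma_i^{e_i}\ne1$, and $\delta_i=0$ otherwise. The cycles of $\sigma_i$ of length less than $\min(e_i,t+1)$ contain a proportion at most $t\eps$ of the points. If $\delta_i>0$, then a proportion at least $\delta$ of the points lie in cycles of length different from $e_i$. Hence
$$\kappa(\sigma_i)\le1/e_i-\delta_i+1/t+t\eps,$$
and \eqref{rh} gives
$$\sum_i(1-1/e_i)+\sum_i\delta_i<2+\delta/42.$$
A sum $\sum(1-1/e_i)$ that exceeds $2$ is at least $2+1/42$. So the sum equals $2$, and all finite $e_i$ are at most $6$. A nonzero $\delta_i$ would be at least $\delta/42$, so all $\delta_i$ vanish. Thus the order of each $\sigma_i$ is at most $e_i$, and the Galois closure has genus at most one.
\end{proof}

\begin{lemma}\label{orb}
Let $N$ be a transitive normal subgroup of $\Gamma$.

a) If $N$ is abelian, then either $f$ is elementary or $n$ is bounded.

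b) If $N=T_1\times\dots\times T_j$, where the $T_i$ are copies of a non-abelian simple group $T$, then $n$ is bounded in terms of $g$ and $|T|$.
\end{lemma}

\begin{proof}
Let $h\ne1$ fix a point $x$. For $u\in N$ put $u_h=u^{-1}huh^{-1}$. Then $h$ fixes $ux$ if and only if $u_h\in N_x$. The elements $u_h$ generate the normal subgroup $[N,h]$ of $N$. This subgroup is nontrivial, because an element that fixes a point and centralizes a transitive group is trivial. We first bound $\fix(h)$ in terms of $[N,h]$.

In case a), $N_x=1$ and $u\mapsto u_h$ is a homomorphism. Hence
\begin{equation}\label{fa}\fix(h)=1/|[N,h]|.\end{equation}

In case b), write $\pi_\Delta$ for the projection of $N$ onto $\prod_{i\in\Delta}T_i$. We claim that $\{1,\dots,j\}$ can be partitioned into sets $\Delta$ of size at most three such that $\pi_\Delta(N_x)$ contains no factor $T_i$. Let $K_i$ be the kernel of the projection $N_x\to T_i$. If this projection is not onto, take $\Delta=\{i\}$. If it is onto, then $K_s=K_i$ for some $s\ne i$. Indeed, otherwise each $K_s$ with $s\ne i$ maps onto $T_i$, being a normal subgroup of $N_x$ of index at most $|T|$ distinct from $K_i$. Their iterated commutator then lies in $N_x\cap T_i$ and maps onto $T_i$. So $T_i\le N_x$, which is impossible as $N$ is faithful and transitive. It remains to split each class of indices with the same kernel into pairs and triples. For these sets $\pi_\Delta(N_x)$ is a diagonal subgroup, and the claim follows.

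Let $[N,h]$ consist of $\rho\ge1$ factors. At least $\rho/3$ of the sets $\Delta$ involve one of these factors. For each such $\Delta$, the condition $\pi_\Delta(u_h)\in\pi_\Delta(N_x)$ fails for some $u$, since $\pi_\Delta([N,h])\not\le\pi_\Delta(N_x)$. This condition depends only on the coordinates of $u$ in $\Delta\cup h^{-1}\Delta$. So for a random $u\in N$ it fails with probability at least $|T|^{-6}$. Each set $\Delta\cup h^{-1}\Delta$ meets at most six others, and hence at least $\rho/21$ of these conditions are mutually independent. Therefore,
\begin{equation}\label{fb}\fix(h)\le(1-|T|^{-6})^{\lceil\rho/21\rceil}.\end{equation}

By \eqref{fa} and \eqref{fb}, Lemma \ref{gap} applies with $\delta=1/2$ and $\delta=|T|^{-6}$ respectively. In case b), if $f$ is elementary then $n\le60$. So let $h_1,\dots,h_s$, $s\le c$, generate a subgroup $\Gamma_1$ of index at most $c$, with $\fix(h_i)\ge\eps$. By \eqref{fa} and \eqref{fb}, the order of $N_1=\prod[N,h_i]$ is bounded, in case b) in terms of $g$ and $|T|$. If $h_i$ fixes $x_i$, then $h_i(ux_i)=uu_{h_i}x_i\in N_1ux_i$ for every $u\in N$. Thus $\Gamma_1$ preserves each orbit of $N_1$. Since $\Gamma_1$ has at most $c$ orbits, $n\le c|N_1|$.
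\end{proof}

\begin{lemma}\label{heis}
Let $N$ be a transitive normal $p$-subgroup of $\Gamma$ such that $N/Z(N)$ is elementary abelian. If $N$ is not abelian, then $p$ is bounded.
\end{lemma}

\begin{proof}
Let $p>3$ and $Z=Z(N)$. The group $Z$ acts semiregularly, and the set $O/Z$ of its orbits is an affine space over $\F_p$ on which $N$ acts by translations. We claim that $\fix(h)\le2/(p-1)$ for $h\ne1$.

If $h$ acts nontrivially on $O/Z$, it acts as an affine map, and $\fix(h)\le1/p$. If $h$ does not centralize $Z$, its fixed points in each $Z$-orbit form the empty set or a coset of $C_Z(h)$, and again $\fix(h)\le1/p$. Otherwise $hy=\gamma(y)y$ for a nontrivial function $\gamma:O/Z\to Z$. Conjugation of $h$ by $u\in N$ translates the argument of $\gamma$. Since $[u,h]\in N$ and $N$ has class at most two, $[u,[u,[u,h]]]=1$. In other words, the third differences of $\gamma$ along $u$ vanish. Writing $Z$ additively, we get
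$$\gamma(u^sy)=\gamma_0+s\gamma_1+\tbinom s2\gamma_2,\qquad\gamma_i\in Z.$$
Choose $y$ with $\gamma_0=\gamma(y)\ne0$. Then this expression vanishes for at most two values $s\in\{1,\dots,p-1\}$, because the corresponding Vandermonde determinants are prime to $p$. The lines through $y$ partition the other points of $O/Z$, and the claim follows.

Apply Lemma \ref{gap} with $\delta=1/2$. If $p$ is large, no element $h\ne1$ has $\fix(h)\ge\eps$. So either $p\le|\Gamma|\le c$, or $f$ is elementary. In the latter case \eqref{el} shows that $N$ is abelian for $p>60$.
\end{proof}

\section{Minimal reducible pairs}
A reducible pair is \emph{minimal} if it becomes irreducible whenever one of its members is replaced by a proper left factor. Every reducible pair has left factors that form a minimal one. Until the proof of Theorem \ref{main}, we fix a minimal reducible pair $A:X\to\Sigma$, $B:Y\to\Sigma$, with $X$ and $Y$ of genus at most $g$.

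Let $R\to\Sigma$ be the smallest Galois covering that factors through $A$ and through $B$. Its group $G$ acts transitively on the generic fibers $\Omega$ and $\Omega'$ of $A$ and $B$. Left factors correspond to quotients of these $G$-sets, and components of \eqref{cu} correspond to $G$-orbits on $\Omega\times\Omega'$. Thus $G$ is intransitive on $\Omega\times\Omega'$, and minimality takes the following form.

\smallskip
\noindent$(*)$ \emph{If $\Omega\to\overline\Omega$ and $\Omega'\to\overline\Omega{}'$ are surjective $G$-maps and $G$ is intransitive on $\overline\Omega\times\overline\Omega{}'$, then both maps are bijective.}
\smallskip

For $N\trianglelefteq G$, the set $\Omega/N$ of $N$-orbits defines a left factor $X_N\to\Sigma$ of $A$, and $X_N$ has genus at most $g$. We write $G_O$ for the stabilizer of an $N$-orbit $O$. If $N_1\le N$ is also normal in $G$, the monodromy group of $X_{N_1}\to X_N$ is the group induced by $G_O$ on $O/N_1$. It has a transitive normal subgroup that is a quotient of $N/N_1$. The same remarks apply to $B$.

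The first assertion of the next lemma is due to Fried \cite{fr1}.

\begin{lemma}\label{fried}
The group $G$ acts faithfully on $\Omega$ and on $\Omega'$. If $1\ne N\trianglelefteq G$, then $G=G_OG_{O'}$ for all $N$-orbits $O\subset\Omega$, $O'\subset\Omega'$. The permutation modules $\C[\Omega]$ and $\C[\Omega']$ have a common faithful irreducible constituent $V$.
\end{lemma}

\begin{proof}
Let $N$ be the kernel of the action on $\Omega'$. Then $G$ has the same number of orbits on $\Omega/N\times\Omega'$ as on $\Omega\times\Omega'$. By $(*)$, $N$ acts trivially on $\Omega$ too, so $N=1$. The same argument applies to the other kernel. Now $(*)$ shows that $G$ is transitive on $\Omega/N\times\Omega'/N$ for every normal $N\ne1$, which is the second assertion.

The number of orbits on $\Omega\times\Omega'$ is the inner product of the two permutation characters. Hence there is a nontrivial common irreducible constituent $V$. If $N$ is its kernel, then $V$ occurs in both $\C[\Omega/N]$ and $\C[\Omega'/N]$. So $G$ is intransitive on $\Omega/N\times\Omega'/N$, and $N=1$.
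\end{proof}

The following lemma is the step that turns information about orbits into information about groups.

\begin{lemma}\label{key}
Let $1\ne N\trianglelefteq G$, and let $O\subset\Omega$, $O'\subset\Omega'$ be $N$-orbits. Let $d$ be the largest dimension of an irreducible constituent of the $G_O$-module $\C[O]$ or of the $G_{O'}$-module $\C[O']$. Then some irreducible character $\theta$ of $N$ occurs in both $\C[O]$ and $\C[O']$, and the sum of the distinct $G$-conjugates of $\theta$ is a faithful character of $N$ of degree at most $d^2$.
\end{lemma}

\begin{proof}
The module $\C[\Omega]$ is induced from $\C[O]$. By Frobenius reciprocity, $V$ and $\C[O]$ have a common irreducible $G_O$-constituent $U$. Define $U'$ similarly. Let $\Theta$, $\Theta_1$, $\Theta_2$ be the sets of irreducible characters of $N$ occurring in $V$, $U$, $U'$. By Clifford's theorem $\Theta$ is a single $G$-orbit. The sum of its elements is faithful because $V$ is.

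Write $\gamma\in G$ as $hh'$ with $h\in G_O$ and $h'\in G_{O'}$. Then
$$\Theta_1\cap\gamma\Theta_2=\Theta_1\cap h\Theta_2=h(\Theta_1\cap\Theta_2).$$
So the size of this intersection does not depend on $\gamma$. Averaging over $G$, we obtain
$$|\Theta_1\cap\Theta_2|=|\Theta_1||\Theta_2|/|\Theta|>0.$$
For $\theta\in\Theta_1\cap\Theta_2$ it follows that $|\Theta|\,\theta(1)\le|\Theta_1|\,\theta(1)\,|\Theta_2|\le\dim U\dim U'\le d^2$.
\end{proof}

Put $c_0=\max(n_0,7)!$, where $n_0$ is as in Theorem \ref{NZ}.

\begin{proposition}\label{alt}
Suppose that $G$ has a perfect normal subgroup $N$ with $N/Z(N)\cong T^k$, where $T$ is a non-abelian simple group of order greater than $c_0$ and $G$ permutes the $k$ factors transitively. Then $A,B$ is a pair of kind 1 or 3 in Theorem \ref{main}.
\end{proposition}

\begin{proof}
Let $Z=Z(N)$ and let $O\subset\Omega$ be an $N$-orbit. The perfect group $N$ acts nontrivially on $O$, so its center is not transitive on $O$. Hence the $G_O$-set $O/Z$ has a primitive quotient $O_1$ with more than one point. It corresponds to an indecomposable covering whose source has genus at most $g$. The group $N/Z$ is transitive on $O_1$, so $|O_1|!\ge|T|$, and Theorem \ref{NZ} applies. We conclude that $T\cong\Alt(\ell)$ with $\ell\ge7$. Moreover, $N/Z$ acts on $O_1$ either through one factor, on points or two-element subsets, or through two factors, in the product action.

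Let $P=P_1\sqcup\dots\sqcup P_k$, where $P_i$ is the natural $\ell$-element set of the $i$th factor. The group $G$ acts transitively on $P$ through
$$G\to\operatorname{Aut}(N/Z)=\Sym(\ell)\wr\Sym(k).$$
To a point of $O_1$, assign the union of the orbits of length at most two of its stabilizer in $N/Z$ on $P$. This is a subset of $P$ of size one or two. The assignment is $G_O$-equivariant, so it extends to a $G$-map from $\Omega$ onto a $G$-orbit $\overline\Omega$ of such subsets. Construct $\overline\Omega{}'$ in the same way.

Some members of $\overline\Omega$ and $\overline\Omega{}'$ intersect, since $G$ is transitive on $P$, and some are disjoint. Thus $G$ is intransitive on $\overline\Omega\times\overline\Omega{}'$. By $(*)$ we may identify $\Omega$ with $\overline\Omega$ and $\Omega'$ with $\overline\Omega{}'$. In particular, $G$ is faithful on $P$. Let $F$ be the covering corresponding to $P$.

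For a subset $x\subset P$, let $J(x)$ be the set of $i$ such that $x$ meets $P_i$. It depends only on the $N$-orbit of $x$. By Lemma \ref{fried}, the number $s=|J(x)\cap J(y)|$ is the same for all $x\in\Omega$ and $y\in\Omega'$. Averaging over $G$ gives
$$ks=|J(x)||J(y)|.$$
Up to interchanging $A$ and $B$, there are four possibilities.
\begin{itemize}
\item $|J(x)|=|J(y)|=1$ and $k=1$. Either $\Omega=\Omega'$, or the degrees are $\ell$ and $\ell(\ell-1)/2$.
\item $|J(x)|=1$, $|J(y)|=2$, and $k=2$. Then $|\Omega|$ is $2\ell$ or $\ell(\ell-1)$, and $|\Omega'|=\ell^2$.
\item $|J(x)|=|J(y)|=2$ and $k=2$. Then $\Omega=\Omega'$.
\item $|J(x)|=|J(y)|=2$ and $k=4$. The sets $J(x)$ and the sets $J(y)$ are the edges of two edge-disjoint regular graphs on four vertices. These have $2$ and $2$, or $2$ and $4$, edges. Each edge accounts for $\ell^2$ points of the fiber.\qedhere
\end{itemize}
\end{proof}

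\begin{proposition}\label{virt}
If $G$ has no subgroup $N$ as in Proposition \ref{alt}, then $G$ has an abelian normal subgroup $M$ such that both $|G:M|$ and the number of generators of $M$ are bounded.
\end{proposition}

\begin{proof}
Let $M$ be a maximal abelian normal subgroup of $G$, possibly trivial, and let $D=C_G(M)$. Let $S/M$ be the product of all minimal normal subgroups $Q/M$ of $G/M$ contained in $D/M$. Then
\begin{equation}\label{sc}C_G(S)=M.\end{equation}
Indeed, $M\le C_G(S)\le D$. If the first inclusion were strict, $C_G(S)$ would contain one of the groups $Q$. That group would be abelian, contrary to the choice of $M$. In particular $S\ne1$.

Each $Q/M$ is a power of a simple group $T$, and we claim that $|T|$ is bounded. If $T$ is not abelian, the derived subgroup $N$ of $Q$ is perfect and $N/Z(N)\cong Q/M$, so $|T|\le c_0$. If $|T|=p$ is prime, then $Q$ is nilpotent and not abelian. Its Sylow $p$-subgroup $Q_p$ is normal in $G$, is not abelian, and is elementary abelian modulo its center. It induces a non-abelian group on one of its orbits in $\Omega$. So $p$ is bounded by Lemma \ref{heis}.

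Grouping together the $Q/M$ with the same $T$, we obtain a series
$$M=S_0\le S_1\le\dots\le S_r=S$$
of normal subgroups of $G$. Its length is bounded, and each $S_i/S_{i-1}$ is a power of a simple group of bounded order. By Lemma \ref{orb}, each covering $X_{S_{i-1}}\to X_{S_i}$ has bounded degree. Here, if the covering is elementary, we use that an elementary abelian $p$-subgroup of its monodromy group has order at most $60p^2$ by \eqref{el}. Therefore an $S$-orbit $O\subset\Omega$ is a union of boundedly many $M$-orbits.

Let $O_0\subset O$ be an $M$-orbit. By Lemma \ref{orb}, a), the covering $X\to X_M$ is elementary or has bounded degree. In both cases the irreducible representations of its monodromy group have bounded dimension. The $G_O$-module $\C[O]$ is induced from the $G_{O_0}$-module $\C[O_0]$, and $|G_O:G_{O_0}|$ is bounded. So the irreducible constituents of $\C[O]$ have bounded dimension. The same holds for $\Omega'$. By Lemma \ref{key}, $S$ has a faithful $G$-invariant character of bounded degree $d$.

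It follows that $M$ embeds in $(\C^*)^d$, so it has $d$ generators. The group $G$ permutes the at most $d$ linear characters of $M$ occurring in this character, and they separate the elements of $M$. Hence $|G:D|\le d!$.

By Jordan's theorem, $S$ has an abelian subgroup of bounded index, and this subgroup also has $d$ generators. Since $S/M$ has bounded exponent, $|S:M|$ is bounded. So the subgroup $D_1\le D$ acting trivially on $S/M$ has bounded index in $G$. Finally, $h\in D_1$ defines a homomorphism $s\mapsto s^{-1}hsh^{-1}$ from $S/M$ to $M$. By \eqref{sc} this embeds $D_1/M$ in $\Hom(S/M,M)$, a group of order at most $|S:M|^d$.
\end{proof}

\begin{proposition}\label{lat}
Suppose that $G$ has a subgroup $M$ as in Proposition \ref{virt}. Then either $|G|$ is bounded, or $A,B$ is a pair of kind 1 or 2 in Theorem \ref{main}.
\end{proposition}

\begin{proof}
We may assume that $M\ne1$. Let $c=|G:M|$, let $e$ be the exponent of $M$, and let $x\in\Omega$, $y\in\Omega'$. Lemma \ref{key} provides a character $\theta$ of $M$ that is trivial on $M_x$ and on $M_y$. Its conjugates separate the elements of $M$, so it has order $e$.

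Let $q>c$ be a divisor of $e$, and use bars for images modulo the subgroup $M^q$ of $q$th powers. The character $\theta^{e/q}$ of $\overline M$ has order $q$ and is trivial on $\overline M_x\overline M_y$. Hence
$$|\overline G_x\overline G_y|\le c^2|\overline M_x\overline M_y|\le c^2|\overline M|/q<|\overline G|.$$
So $G$ is intransitive on $\Omega/M^q\times\Omega'/M^q$, and $M^q=1$ by Lemma \ref{fried}. Thus $e$ has no proper divisor greater than $c$. Consequently $e\le c^2$ or $e$ is prime. If $e$ is bounded, so is $|G|$. We may therefore assume that $e=p$ is a prime exceeding $c$, $60$, and the bound in Lemma \ref{orb}, a).

By the Schur--Zassenhaus theorem, $G=M\rtimes G_0$. After moving $x$ and $y$ within their $M$-orbits, we have
$$G_x=M_xH,\qquad G_y=M_yH',\qquad H,H'\le G_0.$$
Lemma \ref{fried} gives $G_0=HH'$. The covering $X\to X_M$ has degree $|M:M_x|\ge p$, so it is elementary. By \eqref{el}, $|M:M_x|$ is $p$ or $p^2$. The same holds for $M_y$.

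We claim that one of the groups $M_x$, $M_y$ contains the other. This is clear if one of them has index $p$, for then it equals $\ker\theta$. Suppose that both have index $p^2$. Let $H_1$ be the kernel of the action of $H$ on $M/M_x$. The Galois closure of $X\to X_M$ is $R/M_xH_1$. It admits a faithful action of $M/M_x\cong\F_p^2$, so it is a torus on which this group acts by translations. Thus $E=R/MH_1$ is a torus, and $R/M_xH_1\to E$ is its unique unramified Galois covering with group $\F_p^2$. In particular, every element of $M$ with a fixed point on $R$ lies in $M_x$. Define $H_1'$ and $E'$ in the same way from $y$.

The group $I=\langle H_1,H_1'\rangle\le G_0$ fixes $\theta$. Hence $(\ker\theta)I$ is a normal subgroup of index $p$ in $MI$, and it defines a cyclic covering of degree $p$ of $E_0=R/MI$. This covering is unramified. Indeed, every $p$-element of $G$ with a fixed point on $R$ lies in $M_x\le\ker\theta$. So $E_0$ has positive genus, and $E\to E_0$ is an unramified covering of tori of degree prime to $p$. It follows that $R/M_xH_1\to E$ is the pullback of the unramified $\F_p^2$-covering of $E_0$. Since $M\cap M_xH_1=M_x$, the covering $R/M_x\to R/M$ is the pullback of the same covering. The argument applies equally to $M_y$. Hence $M_x=M_y$, and the claim is proved.

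Interchanging $A$ and $B$ if necessary, assume that $M_x\le M_y$. For $h\in H$ and $h'\in H'$ we have
$$(hh')M_y(hh')^{-1}=hM_yh^{-1}\ge M_x.$$
So $M_x$ lies in all conjugates of $M_y$, and $M_x=1$ because $\Omega'$ is faithful.

Let $H''$ be the normalizer of $M_y$ in $G_0$. The $p$-part of the cardinality of $G_0\cdot M_yH''$ is $|M_y|<|M|$, so this product is not $G$. By $(*)$,
$$G_x=G_0,\qquad G_y=M_yH''.$$
If $M_y=1$, then $G_y=G_0$ and the pair is of kind 1.

Otherwise $|M|=p^2$, and $\Lambda=M_y$ is a subgroup of order $p$ that is not normal in $G$. As $X_M=\Sigma$, the covering $A$ is elementary. So $R$ is a torus, and $M$ is its group of $p$-torsion translations. The group $G_0$ acts faithfully on $M$, since $\Omega$ is faithful. Therefore it contains no nontrivial translation, and it is a cyclic group $\mu_m$ fixing a point, which we take as the origin. Since $\pm1$ preserve $\Lambda$ and $G_0$ does not, $m\in\{3,4,6\}$ and $H''=\mu_m\cap\{\pm1\}$. The pair is of kind 2.
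\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A reducible pair has left factors forming a minimal reducible pair, and their sources have genus at most $g$. Propositions \ref{alt}, \ref{virt}, and \ref{lat} show that this minimal pair is of one of the four kinds.

Conversely, a pair with reducible left factors is reducible, so it suffices to check that pairs of kinds 1--3 are reducible. For kind 1, the diagonal is a component. For kind 2, the product of the two stabilizers has at most $2pm<p^2m$ elements, so it is not the whole group. For kind 3, the points of the two fibers are subsets of a fiber of $F$. The pairs of intersecting subsets form a nonempty proper $G$-invariant set.
\end{proof}

\section{Examples and applications}
We first show that the seven series contain minimal reducible pairs of rational functions of arbitrarily large degree.

A pair of kind 2 with $m=4$ or $6$ consists of rational functions. A subgroup of $E[p]\rtimes\mu_m$ properly containing $\mu_m$ contains a nonzero invariant subgroup of $E[p]$, which together with $\Lambda$ spans $E[p]$. A subgroup properly containing $\Lambda\rtimes\{\pm1\}$ contains $E[p]$. Hence the pair is minimal.

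For kind 3, let $a,b$ be coprime positive integers with $a+b=\ell\ge7$, and let $\alpha\ne0$ be small. Put
$$f(x)=x^a(1-x)^b,\qquad h(x)=x^a\Bigl(\frac{x-\alpha}{1-\alpha x}\Bigr)^b.$$
The polynomial $f$ is a familiar source of examples (see \cite{az}, \cite{mu}). Both functions are indecomposable. Indeed, a left factor with a single zero has degree dividing $a$ and $b$, and so does a left factor of $h$ with a single pole. In the remaining cases the right factor is totally ramified at three or more points. Apart from zeros and poles, $f$ has one critical point and $h$ has two, all of them simple. The corresponding critical values of $h$ are $w_0^{\pm1}$, with $w_0$ small.

For general $c\in\C$, consider the functions $F$ given by
$$F=f,\qquad F=f+c/f,\qquad F=f^2+c^2/f^2,\qquad F(x+1/x)=h(x)^4+h(x)^{-4}.$$
The last definition makes sense because $h(1/x)=1/h(x)$. Here $k=1,2,4,4$ respectively. In each case $F$ has an indecomposable right factor of degree $\ell$ and a branch cycle that is a transposition. So its monodromy group contains $N=\Sym(\ell)^k$. On the $k$ blocks, the last two groups induce the Klein group and the dihedral group of order eight.

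We need the components of $F^{(2)}$ defined by $f(x)=f(y)$, by $f(x)f(y)=\pm c$, and by $h(x)h(y)=-1$ or $\sqrt{-1}$. All of them are rational. The first is parametrized by $x/y=s^b$, $(1-y)/(1-x)=s^a$. The curve $f(x)f(y)=c$, taken modulo the interchange of $x$ and $y$, is the rational curve
$$u^av^b=c,\qquad u=xy,\quad v=(1-x)(1-y).$$
The same argument works for $h$, with $v=(x-\alpha)(y-\alpha)/((1-\alpha x)(1-\alpha y))$.

Write $f^{(2)}$ for the rational function given by the first component. Parametrize $u^av^b=c$ by $u=c^{1/a}z^b$, $v=z^{-a}$. Then $f(x)+f(y)$, being a polynomial in $u$ and $v$, becomes a Laurent polynomial $L_c(z)$ of degree $\ell^2$. The first four series of case 3 are realized by the pairs
$$(f,\ f^{(2)}),\quad(f+c/f,\ L_c),\quad(f^{(2)}+c/f^{(2)},\ L_c),\quad(L_c^2-2c,\ L_{-c}^2+2c),$$
and the fifth by the two components defined by $h$. In particular, the curve
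$$L_c(x)^2-L_{-c}(y)^2=4c$$
is reducible.

These pairs are minimal. In each fiber, the stabilizer of an $N$-orbit acts primitively on it. If two points lie in different $N$-orbits, some factor of $N$ fixes one and moves the other. Hence every proper quotient of the fiber is a quotient of its set of $N$-orbits. In all five cases the monodromy group is transitive on the product of the two sets of $N$-orbits, and minimality follows.

\begin{proof}[Proof of Corollary \ref{trig}]
The functions $A$ and $B$ each have a fiber consisting of one point, or of two points of equal multiplicity. This property passes to left and right factors. For a function of degree $n$, it gives a monodromy element whose cycles all have length at least $n/2$. We show that this excludes kinds 2 and 3.

For kind 2, $\deg\widetilde A=p^2$, while the monodromy elements have order at most $\max(p,6)$.

For kind 3, $\widetilde B$ has a right factor whose monodromy group lies in $\Sym(\ell)$ acting on two-element subsets, or in $\Sym(\ell)\wr\Sym(2)$ acting on $\ell^2$ points. On two-element subsets, every permutation has a cycle of length at most $\ell$. On $\ell^2$ points, an element interchanging the two factors has a cycle of length at most $2\ell$. An element $(\sigma_1,\sigma_2)$ of the base group has a cycle of length $\operatorname{lcm}(l_1,l_2)$, where $l_i$ is the length of a shortest cycle of $\sigma_i$. Each $l_i$ equals $\ell$ or is at most $\ell/2$, so this length is less than $\ell^2/2$.
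\end{proof}

\begin{proof}[Proof of Corollary \ref{hil}]
If $t=V(s)$, then, apart from finitely many $t$, the numerator of $W(z)-s$ is a proper factor of that of $A(z)-t$.

For the converse, let $\widehat G$ and $G$ be the arithmetic and geometric monodromy groups of $A$, acting on $\Omega$, and let $R$ be the geometric Galois closure. Let $t\in K$ be a non-critical value with decomposition group $D\le\widehat G$. Then $\widehat G=GD$, and $t$ lifts to a $K$-point of a model of $R/D_0$, where $D_0=D\cap G$. By Faltings' theorem \cite{fal}, after discarding finitely many $t$ we may assume that $R/D_0$ has genus at most one. If the numerator of $A(z)-t$ is reducible, then $D_0$ is intransitive. So $A$ and $R/D_0\to\PP^1$ form a reducible pair.

Apply Theorem \ref{main} with $g=1$; we may assume that $C(1)\ge4$. The hypothesis excludes kind 4, and also kind 2, where the monodromy is solvable. It excludes kind 3 with $k>1$, since each member of such a pair has a left factor of degree $2$ or $4$, or is indecomposable with socle $\Alt(\ell)^2$. It excludes kind 3 with $k=1$ as well: the left factor of $A$ cannot be $F^{(2)}$, and if it is $F$, then $F^{(2)}$ has genus at most one. Thus the pair has a common indecomposable left factor $U$. In other words, $D_0$ fixes a block $\beta$ of the corresponding system of imprimitivity of $G$.

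Let $\beta_1,\dots,\beta_r$ be the distinct images of $\beta$ under $D$. Each $\beta_i$ is fixed by $D_0$ and belongs to a system $\mathcal B_i$ defining an indecomposable left factor $U_i$ of degree $n=\deg U$. The systems $\mathcal B_i$ are distinct, since otherwise $R/D_0$ would cover some $U_i^{(2)}$. They are even pairwise non-isomorphic as $G$-sets, since otherwise the source of $A$ would cover some $U_i^{(2)}$. By Goursat's lemma, $G$ therefore induces at least $\Alt(n)^r$ on $\prod\mathcal B_i$. Hence $\Omega\to\prod\mathcal B_i$ is onto, and $\beta_1\cap\dots\cap\beta_r$ is nonempty.

This intersection is a block of $G$, different from $\Omega$, that is fixed by $D$. Since $\widehat G=GD$, it is also a block of $\widehat G$. By L\"uroth's theorem it defines a decomposition $A=V\circ W$ over $K$ with $\deg V>1$. As $D$ fixes the block, $t\in V(\PP^1(K))$.
\end{proof}

\end{document}
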